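\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\M}{\mathrm M}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[The sharp $A_2$ exponent for the double Hilbert transform]{Weights on rectangles: the sharp $A_2$ exponent for the double Hilbert transform}
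\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the double Hilbert transform satisfies
$$
\|H_1H_2\|_{L^2(w)}\lesssim [w]_{A_{2,\cR}}^{5/4}\,\log^C\big(e+[w]_{A_{2,\cR}}\big),
$$
where $[w]_{A_{2,\cR}}$ is the $A_2$ constant of $w$ over rectangles, and that the exponent $5/4$ is optimal. The upper bound holds for every paraproduct-free bi-parameter singular integral in the plane. The proof does not use bi-parameter sparse domination.
\end{abstract}
\maketitle

\section{Introduction}

The model operator for our problem is the Hilbert transform
$$
Hf(x)=\frac1\pi\,\mathrm{p.v.}\int_\R\frac{f(t)}{x-t}\,dt .
$$
It is bounded on $L^2(w)$ exactly when $[w]_{A_2}=\sup_I\av{w}_I\av{w^{-1}}_I$ is finite, where $\av{\cdot}_I$ is the average over the interval $I$. Buckley \cite{Bu} found the sharp dependence on this constant for the Hardy--Littlewood maximal operator, and Petermichl \cite{P2} found it for $H$:
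\begin{equation}\label{eq:onepar}
\|H\|_{L^2(w)}\lesssim[w]_{A_2}.
\end{equation}
Hyt\"onen's $A_2$ theorem \cite{H2} gives the same linear bound for all Calder\'on--Zygmund operators.

In two parameters the basic operators are the strong maximal operator $\M_\cR$ and the double Hilbert transform $H_1H_2$, where $H_i$ acts on the $i$-th variable of $\R^2$. Both are governed by the constant
$$
[w]_{A_{2,\cR}}=\sup_R\av{w}_R\av{w^{-1}}_R,
$$
the supremum being over rectangles with sides parallel to the axes (see \cite{FS}). Almost every horizontal or vertical slice of $w$ has $A_2$ constant at most $[w]_{A_{2,\cR}}$. Applying the one-parameter theorems twice therefore gives
\begin{equation}\label{eq:iter}
\|\M_\cR\|_{L^2(w)}+\|H_1H_2\|_{L^2(w)}\lesssim[w]_{A_{2,\cR}}^2,
\end{equation}
while power weights show only that the exponent is at least $1$.

Accomazzo, Duoandikoetxea, Nieraeth, Ombrosi and P\'erez \cite{ADNOP} extended the iterated bounds for $\M_\cR$ to Lorentz spaces and raised the question of their sharpness. They suggested that the larger exponents may reflect the failure of sparse domination for rectangles, proved in \cite{BCOR}. For $\M_\cR$ there has been recent progress on both sides. Lerner \cite{L} showed that the linear bound fails by at least a factor $(\log[w]_{A_{2,\cR}})^{1/2}$, and Ombrosi and Rey \cite{OR} lowered the exponents given by iteration.

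Less is known about singular integrals. Barron and Pipher \cite{BP} obtained polynomial bounds for paraproduct-free operators by means of square functions. We are not aware of a published improvement of \eqref{eq:iter} for $H_1H_2$.

The purpose of this paper is to determine the exponent for $H_1H_2$. It is neither $1$ nor $2$, but $5/4$. For comparison, the linear bound \eqref{eq:onepar} is also known to fail for matrix weights, where the sharp exponent is $3/2$ \cite{DPTV}.

\section{Statement of the main results}

Fix a dyadic grid on each axis. Let $h_I$ be the $L^2$-normalized Haar functions, and put $h_{I\times J}=h_I\otimes h_J$ and $\widehat F(R)=\int Fh_R$. We write $\ch^m(I)$ for the dyadic subintervals of $I$ of length $2^{-m}|I|$, and $\ch^i(I\times J)=\ch^{i_1}(I)\times\ch^{i_2}(J)$ for $i=(i_1,i_2)$. A \emph{cancellative shift of complexity at most $k$} is an operator
$$
\mathbb SF=\sum_Q\sum_{R\in\ch^i(Q)}\sum_{R'\in\ch^j(Q)}a_{QRR'}\widehat F(R)h_{R'},
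\qquad |a_{QRR'}|\le\frac{|R|^{1/2}|R'|^{1/2}}{|Q|},
$$
where $Q$ runs over the dyadic rectangles and $i_1,i_2,j_1,j_2\le k$ are fixed. Our general result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every cancellative shift $\mathbb S$ of complexity at most $k$ and every $w\in A_{2,\cR}$,
$$
\|\mathbb S\|_{L^2(w)}\le C\big(1+k+\log[w]_{A_{2,\cR}}\big)^C\,[w]_{A_{2,\cR}}^{5/4}.
$$
\end{theorem}

Together with an example, it gives the result announced above.

\begin{corollary}\label{cor:hilbert}\

1) For every $w\in A_{2,\cR}$,
$$
\|H_1H_2\|_{L^2(w)}\lesssim[w]_{A_{2,\cR}}^{5/4}\log^C\big(e+[w]_{A_{2,\cR}}\big).
$$

2) The exponent is optimal. For every large $K$ there is a weight with $[w]_{A_{2,\cR}}\le K$ and
$$
\|H_1H_2\|_{L^2(w)}\gtrsim K^{5/4}(\log K)^{-5/2}.
$$
\end{corollary}

By Martikainen's representation theorem \cite{M}, a bi-parameter singular integral $T$ whose full and partial paraproducts vanish can be written, for some $\alpha>0$, as
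\begin{equation}\label{eq:rep}
\av{TF,G}=C_T\,\mathbb E\sum_{i,j}2^{-\alpha\max(i_1,i_2,j_1,j_2)}\av{\mathbb S^{ij}F,G}.
\end{equation}
Here the expectation is over pairs of dyadic grids and the $\mathbb S^{ij}$ are cancellative shifts.

\begin{corollary}\label{cor:journe}
Every operator of the form \eqref{eq:rep} satisfies
$$
\|T\|_{L^2(w)}\lesssim_T[w]_{A_{2,\cR}}^{5/4}\log^C\big(e+[w]_{A_{2,\cR}}\big).
$$
\end{corollary}

As in Petermichl and Pott \cite{PP}, we pass through lower square function estimates for $w$ and for $\sigma=w^{-1}$. With $K=[w]_{A_{2,\cR}}$, each of them costs essentially $K^{1/2}$, and this leads to $K^{3/2}$. The gain comes from showing that the two costs cannot be paid in full on the same rectangles. We sort the rectangles by the sign of the last large change of the averages of $\log\sigma$, in each direction. Since $\log w=-\log\sigma$, each sign favors one of the two weights.

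The main tool is the Carleson estimate of Lemma \ref{lem:carl}. It is a two-parameter relative of the summation condition of Fefferman, Kenig and Pipher \cite{FKP}. We prove it with a Bellman function, in the manner of \cite{NTV}, and the argument is close in spirit to Brossard's treatment of two-parameter martingales \cite{Br}. Lemma \ref{lem:typ} plays the role of Cotlar's inequality.

\begin{remark}
We do not determine the correct power of the logarithm. Operators with paraproducts, exponents $p\ne2$ and more than two parameters are not treated.
\end{remark}

Throughout, $A\lesssim B$ means $A\le CB$ with an absolute constant $C$, and subscripts indicate any other dependence. We write $\|g\|_v$ for the norm in $L^2(v)$.

\section{Proof of the main results}

In this section all intervals and rectangles are dyadic, all functions are real, and $\M$ is the dyadic strong maximal operator. We fix $w$ and $k$ and put
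$$
\sigma=w^{-1},\qquad K=[w]_{A_{2,\cR}},\qquad L=1+k+\log K.
$$
We write $A\lessapprox B$ if $A\le CL^CB$. Everything we prove for $\sigma$ also holds for $w$, and also with the two variables interchanged.

Let $\sigma_R=\av{\sigma}_R$, $\ell_R=\av{\log\sigma}_R$ and $\gamma_R=e^{\ell_R}$. Jensen's inequality gives $w_R^{-1}\le\gamma_R\le\sigma_R$, so
\begin{equation}\label{eq:basic}
\gamma_R\le\sigma_R\le K\gamma_R,\qquad \av{e^{|\log\sigma-\ell_R|}}_R\le2K .
\end{equation}
In particular,
\begin{equation}\label{eq:near}
|\ell_{R'}-\ell_R|\le2L\quad\text{if }R'\subset R\text{ and }|R'|\ge\tfrac12 4^{-k}|R|.
\end{equation}
The weights $\sigma^I(y)=\av{\sigma(\cdot,y)}_I$, and almost all slices $\sigma(x,\cdot)$, have dyadic $A_2$ constant at most $K$. Put $\ell(x,J)=\av{\log\sigma(x,\cdot)}_J$. The one-dimensional form of \eqref{eq:basic} and the weak $(1,1)$ inequality give, for almost every $x$,
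\begin{gather}
\Big|\Big\{y\in J:\sup_{y\in J'\subset J}|\ell(x,J')-\ell(x,J)|>t\Big\}\Big|\le2Ke^{-t}|J|,\label{eq:tail}\\
\sum_{J'\subset J}\av{\log\sigma(x,\cdot),h_{J'}}^2\lesssim L^2|J|.\label{eq:bmo}
\end{gather}

The geometric maximal function $\M_0g=\sup_R\exp\av{\log g}_R\one_R$ is at most $(\M g^{1/2})^2$. Hence $\|\M_0g\|_1\le16\|g\|_1$, and the same holds on the line. Iterating Buckley's theorem gives $\|\M\|_{L^2(\sigma)}\lesssim K^2$. Since $\gamma_R\av{g}_R^2\le\M_0(\sigma(\M g)^2)$ on $R$, we obtain the crude bound
\begin{equation}\label{eq:crude}
\int\sup_R\gamma_R\av{g}_R^2\one_R\lesssim K^4\|g\|_\sigma^2 .
\end{equation}

We start with a one-parameter estimate. For a weight $v$ on the line and a family $\cG$ of intervals, write $v_J=\av{v}_J$ and define
$$
\kappa(\cG,v)=\sup_{T\in\cG}\frac1{v(T)}\int_T\sup_{J\in\cG,\,J\subset T}v_J\one_J .
$$
For a function $f$ with values in $\R^n$, let $f^*=\sup_J|\av{f}_J|_\infty\one_J$.

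\begin{lemma}\label{lem:oned}
Let $v$ have dyadic $A_2$ constant at most $K$, let $\cG$ be finite, and let $m\le k$ and $n\le2^k$. For $J\in\cG$, let $d_J$ be a combination of the $h_{J'}$, $J'\in\ch^m(J)$, with coefficients in $\R^n$ and $|d_J|_\infty\le c_J|J|^{-1/2}$. Then $f=\sum_Jd_J$ satisfies
$$
\|f^*\|_v^2\lessapprox\kappa(\cG,v)\sum_{J\in\cG}c_J^2v_J .
$$
\end{lemma}

\begin{proof}
Note that $f^*=\sup_r|\sum_{|J|>r}d_J|_\infty$. Splitting the scales into $k+1$ classes, we may assume that $d_J$ is constant on every smaller member of $\cG$.

The maximal members of $\cG$ are called \emph{tops}. If $T$ is a top, its \emph{successors} are the maximal $J\in\cG$ with $J\subset T$ and $v_J/v_T\notin[\frac12,2]$, and they are tops as well. Let $\cG_T$ consist of the members of $\cG$ whose smallest containing top is $T$.

Put $D(T)=|T|\log v_T-\int_T\log v$, so that $0\le D(T)\le L|T|$. Let $u$ equal $v_{T'}$ on each successor $T'$ of $T$, and $v$ on the rest of $T$. The function $\varphi(t)=t-1-\log t$ is nonnegative, and it is bounded away from zero outside $[\frac12,2]$. Hence, summing over the successors,
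$$
\sum_{T'}|T'|\lesssim\int_T\varphi(u/v_T)=D(T)-\sum_{T'}D(T').
$$
By telescoping, the tops contained in $T$ have total length $\lesssim L|T|$. Integrating over the level sets of $\sup_{T'\subset T}v_{T'}\one_{T'}$, we get
\begin{equation}\label{eq:tops}
\sum_{\text{tops }T'\subset T}v(T')\lesssim L\,\kappa(\cG,v)\,v(T).
\end{equation}

Let $g_T=\sup_r|\sum_{J\in\cG_T,\,|J|>r}d_J|_\infty$. Then $g_T\le\tilde g_T+\max_{J\in\cG_T}c_J|J|^{-1/2}\one_J$, where
$$
\tilde g_T=\sup_{J\in\cG_T}\Big|\sum_{J'\in\cG_T,\ J'\supsetneq J}d_{J'}\Big|_\infty\one_J .
$$
The level sets of $\tilde g_T$ are disjoint unions of members of $\cG_T$, so $\|\tilde g_T\|_v^2\le2v_T\|\tilde g_T\|_2^2$. The space $\ell^\infty_n$ has martingale type $2$ with constant $O(\sqrt{\log2n})$; see \cite{Pi}. With Doob's inequality this gives $\|\tilde g_T\|_2^2\lesssim L\sum_{\cG_T}c_J^2$. Therefore
$$
A:=\sum_T\|g_T\|_v^2\lesssim L\sum_Jc_J^2v_J .
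$$

Finally, $f^*\le G:=\sum_Tg_T$. The sum $\sum_{T'\supsetneq T}g_{T'}$ takes a constant value $G_T\le\inf_TG$ on $T$. By \eqref{eq:tops}, $\sum_TG_T^2v(T)\lesssim L\kappa(\cG,v)\|G\|_v^2$. Hence
$$
\|G\|_v^2=A+2\sum_TG_T\int g_Tv\lesssim A+\big(L\kappa(\cG,v)A\big)^{1/2}\|G\|_v,
$$
and the lemma follows because $\kappa(\cG,v)\ge1$.
\end{proof}

The next lemma is the key estimate. Although there are two parameters, $K$ appears in it only to the first power.

\begin{lemma}\label{lem:carl}
For every finitely supported family of numbers $a_P\ge0$ indexed by rectangles,
$$
\sum_P\frac{\widehat\sigma(P)^2}{\sigma_P}\,a_P\lessapprox K\int\sup_P\gamma_Pa_P\one_P .
$$
\end{lemma}

\begin{proof}
By integrating over level sets, it suffices to show that
\begin{equation}\label{eq:carl}
\sum_{P\subset U}\frac{\widehat\sigma(P)^2}{\sigma_P\gamma_P}\lessapprox K|U|
\end{equation}
for every finite union $U$ of rectangles. We may restrict the sum to $P=I\times J$ with $|J|>2^{-N}$, provided the bound is independent of $N$.

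Denote the halves of an interval $I$ by $I_\pm$, and put
$$
\eta_{I\times J}=\tfrac12(\sigma_{I_+\times J}-\sigma_{I_-\times J}),\qquad \beta_P=\eta_P/\sigma_P .
$$
We have
$$
\log\sigma_{I\times J}-\tfrac12\sum_\pm\log\sigma_{I_\pm\times J}=-\tfrac12\log(1-\beta_{I\times J}^2)\ge\tfrac12\beta_{I\times J}^2 .
$$
Telescoping and \eqref{eq:basic} give, for all $I_0$ and $J$,
\begin{equation}\label{eq:rowcarl}
\sum_{I\subset I_0}\beta_{I\times J}^2|I|\le2L|I_0|.
\end{equation}

Let $\varepsilon=1/(16L)$ and consider the function of three real variables
$$
B(\eta,s,l)=\frac{\eta^2}{s}\,e^{-l}\,\theta,\qquad\text{where }\theta=1+\varepsilon q,\quad q=\log s-l,
$$
in the region $0\le q\le\log4K$. There $1\le\theta\le9/8$. Differentiate along a line with velocity $(\dot\eta,\dot s,\dot l)$, and set
$$
\beta=\eta/s,\qquad X=\beta\dot s/s,\qquad Y=\beta\dot l,\qquad W=\dot\eta/s-X .
$$
The first two derivatives of $\eta^2/s$ are $s\beta(2W+X)$ and $2sW^2$. The product rule then gives
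$$
e^{-q}\ddot B=2\theta W^2+4\varepsilon WX+\varepsilon X^2-4(\theta+\varepsilon)WY-2(\theta+2\varepsilon)XY+(\theta+2\varepsilon)Y^2 .
$$
The first three terms add up to at least $W^2+\varepsilon X^2/2$. Hence the right side is at least $\frac\varepsilon4(W^2+X^2)-\frac C\varepsilon Y^2$, and
\begin{equation}\label{eq:hess}
\ddot B\ge\frac\varepsilon8\,\frac{\dot\eta^2}{se^l}-\frac{CK}{\varepsilon}\,\beta^2\dot l^2 .
\end{equation}

Fix $P=I\times J$ and put $P_\pm=I\times J_\pm$ and $B_P=B(\eta_P,\sigma_P,\ell_P)$. Parametrize the segment between the points $(\eta_{P_\pm},\sigma_{P_\pm},\ell_{P_\pm})$ by $t\in[-1,1]$. Its midpoint corresponds to $P$. Along the segment, Jensen's inequality gives
$$
e^l\le s\le2\sigma_P,\qquad e^{-l}\le2w_P,
$$
so the segment stays in our region. Moreover, $\beta$ lies between $\beta_{P_-}$ and $\beta_{P_+}$, and $e^l\le\gamma_P$ on one half of the segment. The velocity satisfies
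$$
|P|\dot\eta^2=\widehat\sigma(P)^2,\qquad |J|\dot l^2=\av{\lambda_J}_I^2,\qquad\text{where }\lambda_J(x)=\av{\log\sigma(x,\cdot),h_J}.
$$
Integrating \eqref{eq:hess} against $1-|t|$ yields
$$
\frac{\widehat\sigma(P)^2}{\sigma_P\gamma_P}
\le CL\Big(\sum_\pm|P_\pm|B_{P_\pm}-|P|B_P\Big)+CL^2K\sum_\pm\beta_{P_\pm}^2|I|\av{\lambda_J}_I^2 .
$$

We now sum over $P\subset U$ with $|J|>2^{-N}$. For fixed $I$, the first term telescopes in $J$. Since $0\le B_P\le2K\beta_P^2$, its total is at most a constant times
$$
LK\sum_{|J|=2^{-N}}\ \sum_{I:\,I\times J\subset U}\beta_{I\times J}^2|I||J|\le2L^2K|U|,
$$
by \eqref{eq:rowcarl}. For the second term we fix $J$. The dyadic Carleson embedding theorem and \eqref{eq:rowcarl} give
$$
\sum_{I:\,I\times J\subset U}\beta_{I\times J_\pm}^2|I|\av{\lambda_J}_I^2\lesssim L\int_{\{x:\,\{x\}\times J\subset U\}}\lambda_J(x)^2\,dx .
$$
By \eqref{eq:bmo}, applied on each vertical line, the sum of the right side over $J$ is $\lesssim L^3|U|$. This proves \eqref{eq:carl}.
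\end{proof}

The right side of Lemma \ref{lem:carl} can be estimated from the behavior of a function at most points of each rectangle.

\begin{lemma}\label{lem:typ}
There is an absolute constant $c>0$ such that the following hold with $\delta=c/L$.

a) Let $A$ be a finite combination of the $h_{I'}$, $I'\subset I$, and let $SA=(\sum\av{A,h_{I'}}^2h_{I'}^2)^{1/2}$. Outside a subset of $I$ of measure $\delta|I|$,
$$
|A|\lesssim L^{1/2}\big(SA+K^{-2}\av{SA}_I\big).
$$

b) Let $g\ge0$. Suppose that, for each $P$ in some family, the number $a_P$ satisfies $|a_P|\le g$ on $P$ outside a set of measure $2\delta|P|$. Then
$$
\int\sup_P\gamma_Pa_P^2\one_P\lessapprox\|g\|_\sigma^2 .
$$
\end{lemma}

\begin{proof}
We begin with b), which fixes $c$. Let $X=\log\sigma-\ell_P$, and let $\pi$ be the proportion of $P$ on which $X\ge-1$. If $\pi\le\frac12$, then Jensen's inequality and \eqref{eq:basic} give
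$$
\tfrac12\le\av{X_-}_P=\av{X_+}_P\le\pi\log(2K/\pi).
$$
Thus $\pi\ge3\delta$ if $c$ is small. It follows that $\gamma_Pa_P^2\le e\sigma g^2$ on a subset of $P$ of measure $\delta|P|$. Hence $\gamma_P^{1/2}|a_P|\lesssim\delta^{-1}\M(g\sigma^{1/2})$ on $P$, and b) follows from the unweighted $L^2$ bound for $\M$.

For a), the inequality of Chang, Wilson and Wolff \cite{CWW} states that
$$
|\{|A|>ts,\ SA\le s\}|\le2e^{-t^2/2}|I|\qquad(s,t>0).
$$
Apply it with $t=CL^{1/2}$ to the $O(L)$ powers $s$ of $2$ between $K^{-2}\av{SA}_I$ and $4\delta^{-1}\av{SA}_I$. The exceptional sets have total measure at most $\delta|I|/2$ if $C$ is large. The set where $SA>2\delta^{-1}\av{SA}_I$ also has measure at most $\delta|I|/2$.
\end{proof}

We can now state the square function estimates. Let $\cF$ be a finite family of rectangles. We consider functions
\begin{equation}\label{eq:f}
f=\sum_{Q\in\cF}c_Q\sum_{R\in\ch^i(Q)}\epsilon_R\Big(\frac{|R|}{|Q|}\Big)^{1/2}h_R,
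\qquad c_Q\ge0,\quad|\epsilon_R|\le1,\quad i_1,i_2\le k,
\end{equation}
with $i$ fixed, and we put $\|c\|^2=\sum_Qc_Q^2\sigma_Q$. Let $E_\sigma(\cF)$ be the best constant in $\|f\|_\sigma^2\le E_\sigma(\cF)\|c\|^2$. Define the \emph{column constant}
$$
\col_\sigma(\cF)=\sup_I\kappa\big(\{J:I\times J\in\cF\},\sigma^I\big),
$$
and define the \emph{row constant} $\row_\sigma(\cF)$ by interchanging the variables. The $L^1$ bound for $\M_0$ shows that
\begin{equation}\label{eq:dead}
\col_\sigma(\cF),\ \row_\sigma(\cF)\le16\max_{Q\in\cF}\frac{\sigma_Q}{\gamma_Q}\le16K .
\end{equation}

Next we classify the rectangles. Let $\Lambda=20L$, and fix a power of $2$ exceeding all the side lengths in $\cF$. For $Q=I\times J\in\cF$, let $J^0$ be the ancestor of $J$ of that length. Let $J^+$ be the smallest interval with $J\subset J^+\subset J^0$ and
$$
|\ell_{I\times J^+}-\ell_Q|>\Lambda .
$$
If there is no such interval, put $J^+=J^0$. By \eqref{eq:near},
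\begin{equation}\label{eq:flat}
|\ell_{I\times J'}-\ell_Q|\le\Lambda+2L\qquad(J\subset J'\subset J^+).
\end{equation}
We call $Q$ a \emph{vertical drop for $\sigma$} if $J^+=J^0$ or $\ell_{I\times J^+}>\ell_Q+\Lambda$. Horizontal drops are defined by interchanging the variables. Since $\log w=-\log\sigma$, every $Q$ is a vertical drop for $\sigma$ or for $w$, and also a horizontal drop for $\sigma$ or for $w$.

\begin{proposition}\label{prop:square}
Let $\cF$ be a finite family of rectangles.

1) We always have $E_\sigma(\cF)\lessapprox K$.

2) If every member of $\cF$ is a vertical drop for $\sigma$, then $\col_\sigma(\cF)\lesssim L$ and
$$
E_\sigma(\cF)\lessapprox\big(K\row_\sigma(\cF)\big)^{1/2}.
$$
\end{proposition}

\begin{proof}
Let $f$ be as in \eqref{eq:f}, and write
$$
f(x,y)=\sum_I\phi_I(y)h_I(x)=\sum_J\psi_J(x)h_J(y).
$$
Introduce the functions
$$
\Phi^2=\sum_I\phi_I^*(y)^2h_I(x)^2,\qquad\Psi^2=\sum_J\psi_J^*(x)^2h_J(y)^2 .
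$$
For each $I_0$, apply Lemma \ref{lem:oned} to the weight $\sigma^{I_0}$ and the vector $(|I|^{-1/2}\phi_I)_{I\in\ch^{i_1}(I_0)}$, with the numbers $c_{I_0\times J}|I_0|^{-1/2}$. Multiplying by $|I_0|$ and summing gives the first of the bounds
\begin{equation}\label{eq:hybrid}
\|\Phi\|_\sigma^2\lessapprox\col_\sigma(\cF)\|c\|^2,\qquad\|\Psi\|_\sigma^2\lessapprox\row_\sigma(\cF)\|c\|^2 .
\end{equation}
The second is symmetric. Note also that $\sum_R\widehat f(R)^2\sigma_R\le\|c\|^2$.

Expand $\|f\|_\sigma^2$ as a sum over pairs of intersecting rectangles. Two such rectangles either have a common side, or are strictly nested in both variables, or cross each other. This gives
$$
\|f\|_\sigma^2=\sum_I\int\phi_I^2h_I^2\sigma+\sum_J\int\psi_J^2h_J^2\sigma-\sum_R\widehat f(R)^2\sigma_R+2\mathcal N+2\mathcal C,
$$
where the nested and crossing terms are
$$
\mathcal N=\sum_P\widehat\sigma(P)\widehat f(P)\av{f}_P,\qquad
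\mathcal C=\sum_{P=I\times J}\widehat\sigma(P)\av{\phi_I}_J\av{\psi_J}_I .
$$

\emph{Step 1: the crossing term.} For $P=I\times J$ put
$$
A_P=\frac{|\av{\phi_I}_J|}{|I|^{1/2}},\qquad B_P=\frac{|\av{\psi_J}_I|}{|J|^{1/2}},\qquad
\Psi_P^2=\sum_{J'\supset J}B_{I\times J'}^2,\qquad\overline\Psi_P=\frac{\av{\Psi\sigma}_P}{\sigma_P},
$$
and $\chi_P^2=\Psi_P^2+K^{-4}\overline\Psi_P^2$. Summing over the finitely many $P$ with $A_PB_P\ne0$, we have
$$
|\mathcal C|^2\le\Big(\sum_P\frac{\widehat\sigma(P)^2}{\sigma_P}\chi_P^2\Big)\Big(\sum_P\sigma(P)\frac{A_P^2B_P^2}{\chi_P^2}\Big).
$$
On $P$ we have $\Psi_P\le\Psi$, hence $\gamma_P\Psi_P^2\le\M_0(\sigma\Psi^2)$. Also $\gamma_P\overline\Psi_P^2\le\gamma_P^{-1}\av{\Psi\sigma}_P^2$, and this is controlled by \eqref{eq:crude} for the weight $w$. By Lemma \ref{lem:carl}, the first factor is $\lessapprox K\|\Psi\|_\sigma^2$.

The inequality $\Psi\le2\overline\Psi_P$ holds on a subset of $P$ carrying half of its $\sigma$-measure. So the second factor is at most
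$$
2\int\sum_I\phi_I^*(y)^2h_I(x)^2\sum_{J\ni y}\frac{B_{I\times J}^2}{\Psi_{I\times J}^2+\Psi(x,y)^2/(4K^4)}\ \sigma(x,y)\,dx\,dy .
$$
The numbers $\Psi_{I\times J}^2$ are the partial sums of the $B_{I\times J}^2$, and they do not exceed $\Psi(x,y)^2$. Hence the inner sum is at most $\log(1+4K^4)$. We conclude that
$$
|\mathcal C|\lessapprox K^{1/2}\|\Phi\|_\sigma\|\Psi\|_\sigma .
$$
Estimating $\mathcal N$ by the Cauchy--Schwarz inequality and Lemma \ref{lem:carl}, we arrive at
\begin{equation}\label{eq:gram}
\|f\|_\sigma^2\lessapprox\|\Phi\|_\sigma^2+\|\Psi\|_\sigma^2+K^{1/2}\|\Phi\|_\sigma\|\Psi\|_\sigma+K^{1/2}\|c\|\,\mathcal D^{1/2},
\end{equation}
where
$$
\mathcal D=\int\sup_{P:\,\widehat f(P)\ne0}\gamma_P\av{f}_P^2\one_P .
$$

\emph{Step 2: proof of 1).} Let $\widetilde\Phi=\Phi+K^{-2}\M\Phi$ and $\widetilde\Psi=\Psi+K^{-2}\M\Psi$. Their norms in $L^2(\sigma)$ are comparable to those of $\Phi$ and $\Psi$. For $(x,y)\in P=I\times J$,
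$$
f(x,y)-\av{f}_P=\sum_{I'\subset I}\av{\phi_{I'}}_Jh_{I'}(x)+\sum_{J'\subset J}\psi_{J'}(x)h_{J'}(y).
$$
The square functions of these two sums are at most $\Phi(x,y)$ and $\Psi(x,y)$. Apply Lemma \ref{lem:typ} a) to the first sum on $I$, and to the second sum on $J$ for each $x$. Outside a subset of $P$ of measure $2\delta|P|$, we get
$$
|\av{f}_P|\le|f|+CL^{1/2}(\widetilde\Phi+\widetilde\Psi).
$$
By Lemma \ref{lem:typ} b), $\mathcal D\lessapprox\|f\|_\sigma^2+\|\Phi\|_\sigma^2+\|\Psi\|_\sigma^2$. Insert this in \eqref{eq:gram}, use \eqref{eq:hybrid} and \eqref{eq:dead}, and absorb the term containing $\|f\|_\sigma$. The result is
\begin{equation}\label{eq:general}
E_\sigma(\cF)\lessapprox K+\big(K\col_\sigma(\cF)\row_\sigma(\cF)\big)^{1/2}.
\end{equation}

For $Q=I\times J$ put
$$
\mu(Q)=\frac1{\sigma_Q}\Big\langle\sup_{J'\subset J}\sigma_{I\times J'}\one_{J'}\Big\rangle_J\in[1,16K].
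$$
Split $\cF$ into the $O(L)$ families $\cF_m=\{Q:2^m\le\mu(Q)<2^{m+1}\}$. By definition, $\col_\sigma(\cF_m)\le2^{m+1}$. If $I\times J\in\cF_m$ and $x\in I\subset I_0$, then \eqref{eq:basic} gives
$$
\sigma_{I\times J}\le2^{-m}K\big\langle\M_0(\sigma\one_{I_0\times J})(x,\cdot)\big\rangle_J .
$$
Taking the supremum over $I$ and integrating over $I_0$ shows that $\row_\sigma(\cF_m)\le16\cdot2^{-m}K$. Now \eqref{eq:general} gives $E_\sigma(\cF_m)\lessapprox K$, and 1) follows.

\emph{Step 3: the column constant of a family of drops.} From now on, all members of $\cF$ are vertical drops for $\sigma$. Let $I\times J\subset I\times T$ both belong to $\cF$, and put $v=\sigma^I$. If $J^+\supset T$, then $v_J\le e^{2\Lambda}v_T$ by \eqref{eq:flat}. Otherwise $J^+\subsetneq T$, and $v_J\le Ke^{-\Lambda}v_{J^+}$. In both cases, on $J$,
$$
v_J\le\min\big((v\one_T)^*,e^{2\Lambda}v_T\big)+Ke^{-\Lambda}(v\one_T)^* .
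$$
By the weak $(1,1)$ inequality, the integral of the first term over $T$ is at most $(1+2\Lambda)v(T)$. The integral of the second is at most $16K^2e^{-\Lambda}v(T)$. Thus $\col_\sigma(\cF)\lesssim L$.

\emph{Step 4: the nested term for a family of drops.} We claim that
\begin{equation}\label{eq:claim}
\mathcal D\lessapprox\|\Phi\|_\sigma^2+\|\Psi\|_\sigma^2+K^{-1}\|f\|_\sigma^2 .
\end{equation}
Assume this for the moment. With $\rho=\row_\sigma(\cF)\le16K$, the estimates \eqref{eq:hybrid} and \eqref{eq:gram} give
$$
\|f\|_\sigma^2\lessapprox(K\rho)^{1/2}\|c\|^2+\|c\|\,\|f\|_\sigma,
$$
which proves 2).

To prove the claim, let $P=I\times J\in\ch^i(Q)$ with $Q\in\cF$, and let $J^+$ and $J^0$ be the intervals attached to $Q$. By \eqref{eq:near} and \eqref{eq:flat},
\begin{equation}\label{eq:flatP}
\gamma_P\le e^{2\Lambda}\gamma_{I\times J'}\qquad(J\subset J'\subset J^+).
\end{equation}
Moreover, either $J^+=J^0$, in which case $\av{f}_{I\times J^+}=0$, or
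\begin{equation}\label{eq:dropP}
\gamma_P\le e^{4L-\Lambda}\gamma_{I\times J^+}.
\end{equation}

Call $x$ \emph{steady between $J$ and $J'$} if the numbers $\ell(x,J'')$, $J\subset J''\subset J'$, differ from each other by at most $6\Lambda$. Let $J_*$ be the largest interval with $J\subset J_*\subset J^+$ such that the points $x\in I$ that are not steady between $J$ and $J_*$ have measure at most $\delta|I|$. We write
$$
\av{f}_P=a_P+b_P,\qquad b_P=\av{f}_{I\times J_*},
$$
and estimate the two parts separately.

For $a_P$, define
$$
\Theta(x,y)=\sup\big|\av{f(x,\cdot)}_{J_1}-\av{f(x,\cdot)}_{J_2}\big|,
$$
the supremum being over $y\in J_1\subset J_2$ such that $x$ is steady between $J_1$ and $J_2$. Fix $x$. For $m\in\mathbb Z$, let
$$
\cG_m=\{J':\ \psi_{J'}\not\equiv0,\ |\ell(x,J')-6m\Lambda|\le12\Lambda\},\qquad f_m=\sum_{J'\in\cG_m}\psi_{J'}(x)h_{J'}.
$$
Then $\Theta(x,\cdot)\le2\sup_mf_m^*$. The averages of $\sigma(x,\cdot)$ over the members of $\cG_m$ are within a factor $Ke^{24\Lambda}$ of each other. So the weak $(1,1)$ inequality gives $\kappa(\cG_m,\sigma(x,\cdot))\lesssim L$. Each interval belongs to at most five of the families $\cG_m$. Applying Lemma \ref{lem:oned} to each $f_m$, summing in $m$ and integrating in $x$, we find
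$$
\|\Theta\|_\sigma\lessapprox\|\Psi\|_\sigma .
$$
On the other hand, for $x\in I$,
$$
\av{f(x,\cdot)}_J-\av{f(x,\cdot)}_{J_*}=a_P+\sum_{I'\subset I}\big(\av{\phi_{I'}}_J-\av{\phi_{I'}}_{J_*}\big)h_{I'}(x).
$$
The last sum has square function at most $2\Phi(x,y)$ for every $y\in J$. By Lemma \ref{lem:typ} a) and the choice of $J_*$, we have $|a_P|\le\Theta+CL^{1/2}\widetilde\Phi$ on $P$ outside a set of measure $2\delta|P|$. Lemma \ref{lem:typ} b) then gives
$$
\int\sup_P\gamma_Pa_P^2\one_P\lessapprox\|\Phi\|_\sigma^2+\|\Psi\|_\sigma^2 .
$$

For $b_P$, let $V=\sup_R\gamma_R\av{f}_R^2\one_R$, so that $\int V\lesssim K^4\|f\|_\sigma^2$ by \eqref{eq:crude}. If $J_*=J^+$, then $b_P=0$ or \eqref{eq:dropP} holds, and so $\gamma_Pb_P^2\le e^{-16L}V$ on $P$. These rectangles contribute $\lesssim K^{-1}\|f\|_\sigma^2$.

It remains to consider the $P$ with $J_*\ne J^+$. Fix $t>0$. On each vertical line, take the parents of the dyadic intervals contained in $\{V(x,\cdot)>t\}$, and let $\mathcal J_x$ be the maximal ones among these parents. Their total length is at most $2|\{V(x,\cdot)>t\}|$. Let $\mathcal Z_t$ be the set of $(x,y)$ for which there are intervals $y\in J''\subset\bar J\in\mathcal J_x$ with
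$$
|\ell(x,J'')-\ell(x,\bar J)|>3\Lambda .
$$
By \eqref{eq:tail}, $|\mathcal Z_t|\le4Ke^{-3\Lambda}|\{V>t\}|$.

Suppose that $\gamma_Pb_P^2>e^{2\Lambda}t$. By \eqref{eq:flatP}, $I\times J_*\subset\{V>t\}$. So, for $x\in I$, the parent of $J_*$ lies in a member of $\mathcal J_x$. By the maximality of $J_*$, the points $x\in I$ that are not steady between $J$ and that parent have measure greater than $\delta|I|$. For each such point, $\{x\}\times J\subset\mathcal Z_t$. Thus $P\subset\{\M\one_{\mathcal Z_t}>\delta\}$, and this set has measure at most $16\delta^{-2}|\mathcal Z_t|$. Integrating in $t$, we obtain
$$
\int\sup_{P:\,J_*\ne J^+}\gamma_Pb_P^2\one_P\lesssim\delta^{-2}Ke^{-\Lambda}\int V\lesssim K^{-1}\|f\|_\sigma^2 .
$$
This proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $F\in L^2(w)$ put
$$
F_Q^i=\sum_{R\in\ch^i(Q)}(|R|/|Q|)^{1/2}|\widehat F(R)|,
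$$
and define $G_Q^j$ in the same way for $G\in L^2(\sigma)$. Then $|\av{\mathbb SF,G}|\le\sum_QF^i_QG^j_Q$. It suffices to bound this sum over an arbitrary finite family.

Pairing $F$ with the function \eqref{eq:f} given by $c_Q=F_Q^i/\sigma_Q$ and $\epsilon_R=\sgn\widehat F(R)$ shows that
$$
\sum_{Q\in\cF}\frac{(F^i_Q)^2}{\sigma_Q}\le E_\sigma(\cF)\|F\|_w^2 .
$$
The same holds for $G$, with the weights interchanged. Since $\sigma_Qw_Q\le K$, we get
\begin{equation}\label{eq:cs}
\sum_{Q\in\cF}F^i_QG^j_Q\le\big(KE_\sigma(\cF)E_w(\cF)\big)^{1/2}\|F\|_w\|G\|_\sigma .
\end{equation}

Split the given family into $O(L^2)$ families $\cF$ with two properties. First, all members of $\cF$ are vertical drops for the same weight, and horizontal drops for the same weight. Second, there are integers $a,b\ge0$ such that
$$
2^a\le\sigma_Q/\gamma_Q<2^{a+1},\qquad2^b\le w_Q\gamma_Q<2^{b+1}\qquad(Q\in\cF).
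$$
Note that $2^{a+b}\le K$. By symmetry there are two cases.

\emph{Both drops are for $\sigma$.} Proposition \ref{prop:square} 2), with the variables interchanged, gives $\row_\sigma(\cF)\lesssim L$. Hence $E_\sigma(\cF)\lessapprox K^{1/2}$. By part 1), $E_w(\cF)\lessapprox K$.

\emph{The vertical drop is for $\sigma$ and the horizontal drop is for $w$.} By \eqref{eq:dead}, $\row_\sigma(\cF)\lesssim2^a$ and $\col_w(\cF)\lesssim2^b$. Proposition \ref{prop:square} 2) gives $E_\sigma(\cF)\lessapprox(2^aK)^{1/2}$ and $E_w(\cF)\lessapprox(2^bK)^{1/2}$.

In both cases $E_\sigma(\cF)E_w(\cF)\lessapprox K^{3/2}$, and \eqref{eq:cs} gives the bound $K^{5/4}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hilbert}, part 1), and of Corollary \ref{cor:journe}]
By Petermichl's theorem \cite{P1} (see also \cite{H1}), $H$ is a constant multiple of an average, over translated and dilated grids, of the shifts $h_I\mapsto2^{-1/2}(h_{I_-}-h_{I_+})$. Hence $H_1H_2$ is a multiple of an average of cancellative shifts of complexity $1$, and Theorem \ref{thm:main} applies. For Corollary \ref{cor:journe}, the bound in Theorem \ref{thm:main} is polynomial in $k$, so it can be summed in \eqref{eq:rep}.
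\end{proof}

\section{Optimality}

We first build the weight on a torus of high dimension, and then bring it to the plane by substituting widely separated frequencies. This device goes back to Bourgain \cite{Bo}; see \cite{KT} for Nazarov's version of it in weighted counterexamples.

Let $Z$ be a large integer and $N=Z^2$. A point of $(\T^Z)^N$, where $\T=\R/\mathbb Z$, has coordinates $\vartheta^m_k$ with $1\le m\le N$ and $1\le k\le Z$. We call $\vartheta^m\in\T^Z$ the $m$-th \emph{layer}. For $\nu=(m,k)$ and a large integer $t$, put
$$
\theta_\nu(x,y)=t^{a_\nu}x+t^{b_\nu}y,\qquad a_\nu=(m-1)Z+k,\qquad b_\nu=mZ+1-k .
$$
Both frequencies increase from one layer to the next. Within a layer they move in opposite directions.

Let $\mathbb H$ be the Fourier multiplier on $(\T^Z)^N$ whose symbol at a frequency $j\neq0$ is $-\sgn(j_\nu)\sgn(j_{\nu'})$. Here $\nu$ and $\nu'$ are the first and the last index at which $j$ is nonzero, within the last layer in which $j$ does not vanish. The symbol at $j=0$ is $0$. Let $\mathbb H_0$ be the same operator for a single layer.

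Call a product probability measure on $(\T^Z)^N$ \emph{admissible} if there are a layer $m$ and a possibly empty interval of integers $\mathcal V\subset[1,Z]$ with the following properties.
\begin{itemize}
\item The factors in earlier layers are point masses, and those in later layers are Lebesgue measure.
\item In layer $m$, the factors outside $\mathcal V$ are Lebesgue measure.
\item The factors in $\mathcal V$ are point masses, with at most two exceptions. Each exception is the image in $\T$ of a probability density that is bounded by $2/|J|$ and whose support is an interval $J$.
\end{itemize}

\begin{lemma}\label{lem:transfer}
Let $u$ be continuous and positive on $(\T^Z)^N$, and let $w_t=u\circ\theta$. Then
\begin{gather*}
\limsup_{t\to\infty}\,[w_t]_{A_{2,\cR}}\le\sup_{\mu\text{ admissible}}\int u\,d\mu\int u^{-1}d\mu,\\
\liminf_{t\to\infty}\|H_1H_2\|_{L^2(w_t)}\ge\|\mathbb H\|_{L^2(u)} .
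\end{gather*}
\end{lemma}

\begin{proof}
Let $R=I\times J$ be any rectangle, with center $z$, and let $s(r)=\sin(\pi r)/(\pi r)$. For a fixed frequency $j$,
$$
\av{e^{2\pi i\,j\cdot\theta}}_R=e^{2\pi i\,j\cdot\theta(z)}\,s\Big(\sum_\nu j_\nu t^{a_\nu}|I|\Big)\,s\Big(\sum_\nu j_\nu t^{b_\nu}|J|\Big).
$$
We have $s(\sum_\nu j_\nu t^{a_\nu}|I|)=\prod_\nu s(j_\nu t^{a_\nu}|I|)+o(1)$, uniformly in $I$. Indeed, either the largest term of the sum exceeds $t^{1/2}$ in modulus, and both sides are $o(1)$, or all the other terms are $O(t^{-1/2})$. The same holds for $J$. So the $\theta_\nu$ are asymptotically independent on $R$, uniformly in $R$.

Choose $a\in[1,NZ]$ so that $t^{a_\nu}|I|\ge t^{1/2}$ when $a_\nu>a$, and $t^{a_\nu}|I|\le t^{-1/2}$ when $a_\nu<a$. Choose $b$ in the same way for $J$. If $a_\nu>a$ or $b_\nu>b$, the law of $\theta_\nu$ on $R$ is asymptotically Lebesgue measure. If $a_\nu<a$ and $b_\nu<b$, it is asymptotically a point mass. At most two indices remain, and for them the law is a convolution of two uniform distributions.

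The resulting product measure $\mu_R$ is admissible, with $m$ determined by $(m-1)Z<\min(a,b)\le mZ$. Approximating by trigonometric polynomials, we find that $\av{g\circ\theta}_R-\int g\,d\mu_R\to0$ uniformly in $R$ for every continuous $g$. This proves the first assertion.

If $F$ is a trigonometric polynomial and $t$ is large, the periodic double Hilbert transform of $F\circ\theta$ is $(\mathbb HF)\circ\theta$. Test $H_1H_2$ on $(F\circ\theta)\one_{[0,r]^2}$ against $(G\circ\theta)\one_{[0,r]^2}$, divide by $r^2$, and let $r\to\infty$. By Plancherel's theorem the pairing tends to $\av{\mathbb HF,G}$. As $t\to\infty$, the weighted norms of $F\circ\theta$ and $G\circ\theta$ over one period tend to $\|F\|_u$ and $\|G\|_{u^{-1}}$. The second assertion follows by density.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hilbert}, part 2)]
\emph{One layer.} On $\T$ let
$$
\omega(r)=\frac{c_Z}{\operatorname{dist}(r,\mathbb Z)+Z^{-4}},
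$$
where $c_Z\sim1/(8\log Z)$ is chosen so that $\int\omega=1$. Direct computation shows that, for large $Z$,
\begin{equation}\label{eq:omega}
\av{\omega}_J\lesssim\log Z\,\inf_J\omega\ \text{ for all intervals }J,\qquad
\int_{\{\omega<20Z\}}\omega\le\frac12,\qquad\int\omega^{1/2}\le\frac12 .
\end{equation}
For an interval of integers $A\subset[1,Z]$, possibly empty, let $\Pi_A=\prod_{k\in A}\omega(\vartheta_k)$ on $\T^Z$. Put
$$
\Pi=\max_A\Pi_A,\qquad\Omega=\Pi_{[1,Z]},\qquad v=1+Z^{-3}\Pi+Z^{-1}\Omega .
$$
Then $\int v\le3$. Doob's inequality, applied for each left endpoint of $A$, gives $|\{\Pi\ge20Z\}|\le1/20$. Choose a compact set $\cE\subset\{\Pi<20Z\}$ that is even in each variable and has measure $4/5$. Then choose a continuous function $\chi$ with
$$
\one_\cE\le\chi\le\one_{\{\Pi<20Z\}},\qquad\rho:=\int\chi\le(1+N^{-1})|\cE| .
$$

\emph{The weight.} Put $\sigma_{N+1}=N$ and, for $m=N,\dots,1$,
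$$
\sigma_m=v(\vartheta^m)^{\chi(\vartheta^m)-1}\big(\sigma_{m+1}/\rho\big)^{\chi(\vartheta^m)} .
$$
Our weight is $u=1/\sigma_1$. By the inequality between the geometric and arithmetic means,
\begin{equation}\label{eq:amgm}
\sigma_m\le v^{-1}+\rho^{-1}\chi\,\sigma_{m+1},\qquad\sigma_m^{-1}\le v+\rho\chi\,\sigma_{m+1}^{-1},
\end{equation}
where $v$ and $\chi$ are evaluated at $\vartheta^m$. Since $\rho\le9/10$, induction gives $\int\sigma_m\le2N$ and $\int\sigma_m^{-1}\le16$ for all $m$.

\emph{The $A_2$ constant.} Let $\mu$ be admissible, with layer $m$ and interval $\mathcal V$. On the support of $\mu$, the function $\sigma_1$ is a constant multiple of $\sigma_m^\alpha$ for some $\alpha\in[0,1]$. By Jensen's inequality it is enough to estimate the product for $\sigma_m$. By \eqref{eq:amgm},
\begin{equation}\label{eq:prod}
\int\sigma_m\,d\mu\int\sigma_m^{-1}d\mu\lesssim\Big(\int v^{-1}d\mu+N\int\chi\,d\mu\Big)\int v\,d\mu .
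\end{equation}
Let $\pi$ be the infimum of $\Pi(\vartheta^m)$ on the support of $\mu$. For every interval $A$, the set $A\cap\mathcal V$ is again an interval. So \eqref{eq:omega} gives $\int\Pi_A\,d\mu\lesssim\pi\log^2Z$. There are $O(Z^2)$ intervals $A$, and therefore
$$
\int v\,d\mu\lesssim(1+\pi/Z)\log^2Z,\qquad\int v^{-1}d\mu\le(1+\pi/Z^3)^{-1}.
$$
Moreover, $\int\chi\,d\mu=0$ unless $\pi<20Z$. Hence \eqref{eq:prod} is $\lesssim Z^2\log^2Z$.

\emph{The norm.} Let $\psi=\one_\cE/\rho$ and $\tau=\int\psi$, so that $1/3\le\tau^N\le1$. Let $\Omega'=\Omega\one_{\{\Pi\ge20Z\}}$, and define
$$
F=N\prod_{m=1}^N\psi(\vartheta^m),\qquad G=\sum_{m=1}^NG_m,\qquad G_m=\Omega'(\vartheta^m)\prod_{n<m}\one_\cE(\vartheta^n).
$$
On the support of $F$ we have $\sigma_1=F$, so $\|F\|_u^2=\int F\le N$. The $G_m$ have disjoint supports. On the support of $G_m$,
$$
\sigma_1=\rho^{1-m}/v(\vartheta^m)\le\rho^{1-m}Z/\Omega(\vartheta^m).
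$$
Hence $\|G\|_{u^{-1}}^2\le NZ$.

The functions $\psi$ and $\Omega$ are even in each variable. In $\av{\mathbb H_0\psi,\Omega}$, the frequencies with at least two nonzero entries therefore cancel in pairs, by changing the sign of the last nonzero entry. On the frequencies with exactly one nonzero entry, the symbol is $-1$. By \eqref{eq:omega},
$$
\av{\mathbb H_0\psi,\Omega}=\sum_{k=1}^Z\frac1\rho\Big(|\cE|-\int_\cE\omega(\vartheta_k)\Big)\ge\frac{3Z}{10}.
$$
Also $\|\psi\|_2\le2$ and $\|\Omega-\Omega'\|_2^2\le(20Z)^{3/2}\int\Omega^{1/2}\le1$. Thus $\av{\mathbb H_0\psi,\Omega'}\ge3Z/10-2$.

Since $G_m$ does not depend on the later layers, we may integrate these out of $F$ when computing $\av{\mathbb HF,G_m}$. This produces the factor $N\tau^{N-m}$. The frequencies that do not vanish in layer $m$ then contribute $\tau^{m-1}\av{\mathbb H_0\psi,\Omega'}$. As $\mathbb H$ is a contraction on unweighted $L^2$, the other frequencies contribute at most
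$$
\Big\|\prod_{n<m}\psi(\vartheta^n)\Big\|_2\Big\|\prod_{n<m}\one_\cE(\vartheta^n)\Big\|_2=\tau^{m-1}
$$
in modulus. Therefore
$$
\av{\mathbb HF,G_m}\ge N\tau^{N-1}(3Z/10-3)\gtrsim NZ .
$$
Summing over $m$, we conclude that
$$
\|\mathbb H\|_{L^2(u)}\gtrsim\frac{N^2Z}{N^{1/2}(NZ)^{1/2}}=Z^{5/2}.
$$

By Lemma \ref{lem:transfer}, for large $t$ the weight $w=w_t$ satisfies
$$
[w]_{A_{2,\cR}}\lesssim Z^2\log^2Z,\qquad\|H_1H_2\|_{L^2(w)}\gtrsim Z^{5/2}.
$$
Taking $Z$ to be the integer part of a small multiple of $K^{1/2}/\log K$ completes the proof.
\end{proof}

\end{document}
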